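# Affine Multiple Dirichlet Series and the Fourth Moment of Quadratic L-functions for Every Odd q

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured asymptotic formula for the fourth moment of quadratic Dirichlet $L$-functions over $\mathbb F_q(T)$, with a power saving, for every odd $q$. The proof continues the twisted quadratic multiple Dirichlet series of type $D_4^{(1)}$, with polynomial growth in the conductor, by means of a quantum group at a root of unity.

**Contents.** 1. Introduction. 2. The affine root system and quantum shuffle algebras. 3. Perverse sheaves on spaces of polynomials. 4. Twisted multiple Dirichlet series. 5. The fourth moment.

## 1. Introduction

Let $q$ be an odd prime power and $\mathcal H_n$ the set of monic squarefree polynomials of degree $n$ over $\mathbb F_q$. The fourth moment of $L(s,\chi_D)$ over $D\in\mathcal H_n$ is governed by a multiple Dirichlet series whose symmetries form the affine Weyl group of type $D_4^{(1)}$. We prove two results, with no further condition on $q$.

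(i) This series, twisted by arbitrary quadratic characters, continues to the whole fundamental chamber of the Tits cone and grows polynomially in the conductor.

(ii) The fourth moment satisfies the conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith [CFKRS], in the function field form of Andrade and Keating [AK], with a power saving.

Patnaik and Puskás [PP] constructed metaplectic covers of Kac-Moody groups and computed their Whittaker functions, with a view to the local factors of such series. It has been hoped that Eisenstein series on these covers would supply the analytic continuation needed for moments (see [DT, §1]). The fourth moment is the first case in which the group is infinite-dimensional. We obtain the continuation here by a different route.

### 1.1. Summary of results

**1.1.1. The fourth moment.** For $D\in\mathcal H_n$ with $n\ge1$, put $L_D(u)=\sum_f\chi_D(f)(q^{-1/2}u)^{\deg f}$, summed over monic $f$. This is a polynomial of degree $n-1$, and $L(\frac12,\chi_D)=L_D(1)$. It satisfies $L_D(u)=X_n(u)L_D(u^{-1})$, where
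$$X_n(u)=u^{n-1}\quad(n\text{ odd}),\qquad X_n(u)=u^{n-2}\,\frac{1-q^{-1/2}u}{1-q^{-1/2}u^{-1}}\quad(n\text{ even}).$$
For monic $m$ and $\mathbf u=(u_1,\dots,u_4)$, set
$$M_n(\mathbf u)=\sum_{D\in\mathcal H_n}\chi_D(m)\prod_{i=1}^4L_D(u_i),$$
$$E_m(\mathbf u)=\sum_{mf_1f_2f_3f_4=\square}\ \prod_{P\mid mf_1f_2f_3f_4}\frac{|P|}{|P|+1}\ \prod_{i=1}^4(q^{-1/2}u_i)^{\deg f_i}.$$
The Euler product shows that $E_m(\mathbf u)\prod_{i\le j}(1-u_iu_j)$ is holomorphic for $|u_i|<q^{1/4}$. For $S\subset\{1,2,3,4\}$, let $\mathbf u^S$ be obtained from $\mathbf u$ by inverting the $u_i$ with $i\in S$.

**Theorem A.** *There is an absolute constant $\eta>0$ such that, for every odd $q$, every monic $m$, all $n\geq1$ and all $|u_i|=1$,*
$$M_n(\mathbf u)=(q^n-q^{n-1})\sum_S E_m(\mathbf u^S)\prod_{i\in S}X_n(u_i)+O_q\big(|m|\,q^{(1-\eta)n}\big).$$

The poles of the individual terms cancel in the sum over $S$. In particular,
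$$\sum_{D\in\mathcal H_{2g+1}}L(\tfrac12,\chi_D)^4=q^{2g+1}R(2g+1)+O_q\big(q^{(1-\eta)(2g+1)}\big),$$
where $R$ is the polynomial of degree $10$ predicted in [AK].

**1.1.2. Continuation of the multiple Dirichlet series.** Let $Z(u;h,\psi)$ be the series of type $D_4^{(1)}$ in the variables $u=(u_0,\mathbf u)$, with the primes dividing a squarefree $h$ removed and with a quadratic twist $\psi$ modulo $h$. It is defined in §4.2.1. Taking products over the positive roots, put
$$\Delta(u)=\prod_{\beta>0}(1-qu^{2\beta})^{\operatorname{mult}\beta},\qquad H(r)=\prod_{\beta>0}(1-r^\beta)^{-\operatorname{mult}\beta}.$$

**Theorem B.** *The power series $\Delta(u)Z(u;h,\psi)$ converges on the open unit polydisc. If $|u_i|\le r_i<1$ for all $i$, then*
$$|\Delta(u)Z(u;h,\psi)|\le e^{2qH(r)}H(r)^{2\deg h}.$$

In the coordinates $u_i=q^{1/2-s_i}$, the unit polydisc is the chamber $\operatorname{Re}s_i>\frac12$.

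**1.1.3. The method.** Cohomological approaches to moments have required $q$ to be large. They save a power of $q$ in each degree but lose the Betti numbers, which grow exponentially. We use sheaves whose Betti numbers grow like the enveloping algebra of an affine Lie algebra, that is, subexponentially. There are three steps.

**S1.** We enlarge the small quantum group $\mathfrak B$ at a fourth root of unity to a Hopf algebra $\mathcal U$ containing the divided powers. Modulo $2$, the dual of $\mathcal U$ is a polynomial ring. This bounds both the dimension of its homology and the degrees in which that homology lies.

**S2.** The Kapranov-Schechtman correspondence turns $\mathfrak B$ and $\mathcal U$ into perverse sheaves. The first gives $Z$, and the second gives $Z$ divided by zeta functions indexed by roots. Deligne's bounds and S1 then give Theorem B.

**S3.** We sieve to squarefree $D$. For small $q$ the bound of Theorem B is too weak in $h$ for the sieve to converge. Interpolating it with the Lindelöf bound gives convergence slightly beyond the main pole, and this suffices.

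The constant $\eta$ is effective but small, and we do not obtain the secondary terms conjectured in [DT]. We do not decide whether the imaginary roots in $\Delta$ give actual poles. For the fifth and higher moments the root multiplicities grow exponentially, and the argument gives nothing for small $q$.

**1.1.4. Relation to earlier work.** Florea [Fl] determined the three leading coefficients of $R$, with an error that saves a power of $g$. The full conjecture, for every moment, is known when $q$ is large in terms of the order of the moment [BDPW, MPPRW].

Bucur and Diaconu [BD] introduced the affine root system into this problem. Diaconu, Paşol and Popa [DPP] continued the untwisted series, related it to the formula of [PP], and obtained an asymptotic for a weighted fourth moment. Removing their weights requires twisted series with control of the conductor; the sieve goes back to Diaconu [Di] and is described in [DT]. For twisted series of general Kac-Moody type, Popa and Walsh [PW] continue to a subset of the Tits cone.

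The coefficients of $Z$ are those of Diaconu-Paşol [DP], in Sawin's description by perverse sheaves [Sa]. Their connection with Nichols algebras is used by Sawin and Whitehead [SW]. The dictionary between Hopf algebras and sheaves is due to Kapranov and Schechtman [KS1, KS2], following [BFS]. Quantum shuffle algebras entered function field statistics in [ETW]; see also [Ma]. The algebra $\mathcal U$ is a version of Lusztig's divided power algebra, and its Frobenius quotient is his [Lu]. That the dual Frobenius centre controls the cohomology of a small quantum group is the idea of Ginzburg and Kumar [GK].

### 1.2. Basic notation

**1.2.1.** Polynomials in $\mathbb F_q[T]$ are monic, $P$ denotes a prime, and $|f|=q^{\deg f}$. Let $\chi$ be the quadratic character of $\mathbb F_q$. We put $\operatorname{Res}(g,f)=\prod_{f(b)=0}g(b)$ and $\chi_g(f)=\chi(\operatorname{Res}(g,f))$. Thus $\chi_g(f)=\chi(-1)^{\deg f\deg g}\chi_f(g)$.

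**1.2.2.** Let $I=\{0,1,2,3,4\}$ and $Q=\mathbb Z^I$, with basis $\alpha_i$ and positive cone $Q_+$. For $d\in Q_+$ we write $|d|=\sum d_i$ and $u^d=\prod u_i^{d_i}$, and we call $d_0$ the *level* of $d$. Throughout, $x_i=q^{-1/2}u_i$.

A tuple $\mathbf f=(f_0,\dots,f_4)$ has a degree in $Q_+$, and $x^{\mathbf f}$ means $x^{\deg\mathbf f}$. We write $P^d=(P^{d_0},\dots,P^{d_4})$. Two tuples are *coprime* if the products of their entries are. A function $c$ on tuples is *twisted multiplicative* if $c(1,\dots,1)=1$ and, for coprime tuples,
$$c(\mathbf{fg})=c(\mathbf f)c(\mathbf g)[\mathbf f,\mathbf g],\qquad[\mathbf f,\mathbf g]:=\prod_{i=1}^4\chi_{f_0}(g_i)\chi_{g_0}(f_i).$$
Its values at the tuples $P^d$, $d\ne0$, may be prescribed freely and determine it.

**1.2.3.** We fix a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. For perverse sheaves and weights we refer to [BBD]. If $A$ is a connected graded algebra, $A_+$ is its augmentation ideal and $\operatorname{Tor}^A$ means $\operatorname{Tor}^A(\mathbb C,\mathbb C)$. Duals of graded objects are graded duals.

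## 2. The affine root system and quantum shuffle algebras

This section carries out S1. Its results are Propositions 2.2.3 and 2.3.1.

### 2.1. The root system

**2.1.1.** In the Dynkin diagram $D_4^{(1)}$, the node $0$ is joined to each of $1,\dots,4$. Let $\mathfrak n$ be the positive part of the affine Lie algebra; it is presented by the Serre relations [Kac, Theorem 9.11].

The positive roots of level $0$ are $\alpha_1,\dots,\alpha_4$. Those of level $1$ are the sixteen roots $\alpha_0+\sum_{i\in S}\alpha_i$. All of these have multiplicity one. At each positive level the multiplicities add up to $16$ or $12$. Hence, for $r\in[0,1)^I$,
$$\sum_d\dim U(\mathfrak n)_d\,r^d=H(r)\le\prod_{i=1}^4(1-r_i)^{-1}\prod_{k\ge1}(1-r_0^k)^{-16}<\infty.\tag{2.1}$$

### 2.2. Quantum shuffle algebras

**2.2.1.** Let $v$ be an indeterminate. Put $v_{ii}=v$, $v_{0i}=v^{-1}$ for $i\ge1$, and $v_{ij}=1$ otherwise. The *quantum shuffle algebra* is the free $\mathbb Z[v^{\pm1}]$-module on the words in $I$, with deconcatenation as coproduct. The product of two words is the sum of their shuffles. A shuffle carries a factor $v_{ij}$ each time a letter $i$ of the first word is placed after a letter $j$ of the second.

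This is a $Q_+$-graded Hopf algebra for the braiding $(v_{ij})$. Write $[i^a]$ for the word with $a$ letters $i$. Then $[i^a][i^b]=\binom{a+b}{a}_v[i^{a+b}]$. If $i\neq j$ are not adjacent, then $[i^a]$ and $[j^b]$ commute. For adjacent nodes we have the higher Serre relations [Lu, §7.1].

**Lemma.** *If $i,j$ are adjacent and $N>b$, then*
$$\sum_{a=0}^N(-1)^av^{\binom a2-a(N-1)}v_{ij}^{-ab}\,[i^a][j^b][i^{N-a}]=0.$$

*Proof.* Fix a word, and let $n_k$ be the number of letters $j$ following its $k$-th letter $i$. That letter $i$ comes from either the first or the last factor. Summing over these choices and using $v_{ij}v_{ji}=v^{-1}$, the coefficient of the word is
$$\prod_{k=1}^Nv_{ji}^{n_k}\big(1-v^{k+n_k-N}\big).$$
The sequence $k+n_k$ starts at most at $N$, ends at least at $N$, and increases by at most one at each step. So some factor vanishes. ∎

**2.2.2.** Now set $v=-1$, and call the resulting ring $\mathfrak A_{\mathbb Z}$. Let $\mathfrak B_{\mathbb Z}$ be the subring generated by the letters $[i]$, and $\mathcal U_{\mathbb Z}$ the subring generated by all $[i^a]$. Both are Hopf algebras, free of finite rank in each degree. Write $\mathfrak B\subset\mathcal U\subset\mathfrak A$ for the complexifications. Then $\mathfrak B$ is the Nichols algebra, $\mathcal U$ is generated by the $[i]$ and $[i^2]$, and the primitive elements of either are spanned by the letters.

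**Lemma.** *We have $\dim\mathcal U_d\le\dim U(\mathfrak n)_d$.*

*Proof.* Over $\mathbb Q(v)$, the products of the $[i^a]$ span the algebra generated by the letters. The letters satisfy the commutation relations above and Lemma 2.2.1 with $(N,b)=(2,1)$. At $v=1$ these relations present $U(\mathfrak n)$. So the products of degree $d$ have rank at most $\dim U(\mathfrak n)_d$ over $\mathbb Q(v)$, and their rank at $v=-1$ is no larger. ∎

**2.2.3. The Frobenius quotient.**

**Proposition.** *There is a graded quotient $\mathfrak z=\bigoplus_\beta\mathfrak z_\beta$ of $\mathfrak n$, and an increasing Hopf filtration of $\mathcal U$, such that*
$$\operatorname{gr}^k\mathcal U=\mathfrak B\otimes\operatorname{Sym}^k\mathfrak z.$$
*Here $\operatorname{gr}\mathcal U$ is the tensor product of Hopf algebras, and $\mathfrak z_\beta$ is primitive of degree $2\beta$.*

*Proof.* By Lemma 2.2.1 with $(N,b)=(2,1)$, the commutator of $[i^2]$ with any letter lies in $\mathfrak B_+$. Hence $\mathfrak B_+\mathcal U$ is a Hopf ideal. Let $\pi$ be the quotient map.

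The quotient is generated by the primitive elements $\pi[i^2]$. It lives in degrees $2Q$, which braid trivially with everything. Since $[i^3]=[i][i^2]$ and $[i^4]=\frac12[i^2]^2$, the case $(N,b)=(4,2)$ gives the Serre relations for the $\pi[i^2]$. So the quotient is $U(\mathfrak z)$ for a quotient $\mathfrak z$ of $\mathfrak n$, with degrees doubled.

Compose $\pi\otimes1$ with the coproduct, or with the coproduct followed by the flip. This gives two algebra maps $\mathcal U\to U(\mathfrak z)\otimes\mathcal U$, and they agree on the generators. Therefore the polynomial algebra $C=U(\mathfrak z)^*$ is a central Hopf subalgebra of $\mathcal U^*$.

A connected graded Hopf algebra is free over any Hopf subalgebra ([MM, §4]; the proof is unaffected by the braiding). Apply this to $\mathfrak B\subset\mathcal U$ and to $C\subset\mathcal U^*$. Comparing dimensions shows that the surjection $\mathcal U^*/C_+\mathcal U^*\to\mathfrak B^*$ is bijective.

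The powers of $C_+\mathcal U^*$ form a Hopf filtration. In its associated graded, $C_+/C_+^2=\mathfrak z^*$ is central and primitive. By freeness the associated graded is $\mathfrak B^*\otimes\operatorname{Sym}\mathfrak z^*$. Now dualize. ∎

### 2.3. Homological estimates

**2.3.1.** Put $\tau(d)=\sum_j\dim(\operatorname{Tor}_j^{\mathfrak B^*})_d$.

**Proposition.** *For $r\in[0,1)^I$ and $t\ge0$,*
$$\sum_{j,d}\dim(\operatorname{Tor}_j^{\mathcal U^*})_d\,t^jr^d\le e^{tH(r)},\qquad\sum_d\tau(d)r^d<\infty.$$

*Proof.* The bar complexes are defined over $\mathbb Z$ and are free of finite rank in each degree. Their homology can only grow on reduction modulo $2$, so it suffices to work there.

Modulo $2$ the braiding is trivial, and $\mathcal U_{\mathbb Z}/2$ and $\mathfrak B_{\mathbb Z}/2$ are cocommutative because their generators are. Their duals are connected graded commutative Hopf algebras over $\mathbb F_2$. By Borel's theorem [MM, Theorem 7.11], each dual is a tensor product of algebras $\mathbb F_2[w]$ and $\mathbb F_2[w]/(w^{2^k})$ on homogeneous generators $w$. In both cases $\sum_wr^{\deg w}\le H(r)$, by Lemma 2.2.2.

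A factor of either kind has total Tor series at most $(1-r^{\deg w})^{-1}$. This proves the second assertion.

On the dual of $\mathcal U_{\mathbb Z}/2$, squaring is a Hopf endomorphism. Its transpose is an algebra endomorphism sending $[i^{2a}]$ to $[i^a]$, and is therefore surjective. So squaring is injective, and no truncated factors occur. The Tor algebra is then exterior on the generators, with series $\prod_w(1+tr^{\deg w})\le e^{tH(r)}$. ∎

## 3. Perverse sheaves on spaces of polynomials

We define two families of sheaves, study them over $\mathbb C$ using §2, and transfer the results to $\mathbb F_q$.

### 3.1. The sheaves

**3.1.1.** Let $\mathbb A^d$ be the affine space of tuples $\mathbf f$ of degree $d$, or equivalently of $I$-coloured effective divisors on the line. Consider the affine open embeddings
$$\mathbb A^d_\circ\xrightarrow{\ j\ }\mathbb A^d_\bullet\xrightarrow{\ j'\ }\mathbb A^d.$$
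On $\mathbb A^d_\bullet$ the $f_i$ are pairwise coprime, and on $\mathbb A^d_\circ$ they are also squarefree. Let $\mathcal L$ be the quadratic Kummer sheaf of the function $\prod_{i\ge1}\operatorname{Res}(f_0,f_i)$ on $\mathbb A^d_\circ$. Over $\mathbb F_q$ or $\mathbb C$, put
$$K_d=(j'j)_{!*}\mathcal L[|d|],\qquad\widehat K_d=j'_{!*}\,j_*\mathcal L[|d|].$$
Over $\mathbb F_q$, the sheaf $K_d$ is pure of weight $|d|$.

**3.1.2. Factorization.** Multiplication $\mathbb A^d\times\mathbb A^e\to\mathbb A^{d+e}$ is finite; we write $\star$ for the direct image of an external product along it. It is étale on the coprime locus. There the pullback of $K_{d+e}$ is $K_d\boxtimes K_e$, tensored with the Kummer sheaf of
$$\prod_{i\ge1}\operatorname{Res}(f_0,g_i)\operatorname{Res}(g_0,f_i).$$
The same holds for $\widehat K$. Indeed, this is true for $\mathcal L$, and the extensions above commute with étale pullback and external products.

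**3.1.3.** Let $\mathcal S^k=\bigoplus_e\mathcal S^k_e$ be the $k$-th symmetric power, with respect to $\star$, of
$$\bigoplus_\beta\mathfrak z_\beta\otimes\overline{\mathbb Q}_\ell[1],$$
where the $\beta$-summand is placed on the line $\{(T-b)^{2\beta}\}\subset\mathbb A^{2\beta}$. Symmetric powers obey the sign rule, so the stalk of $\mathcal S^k$ at $T^e$ is $(\wedge^k\mathfrak z)_e[k]$.

### 3.2. Computations over the complex numbers

**3.2.1.** Stratify $\mathbb A^d(\mathbb C)$ by the multiplicities $d_1,\dots,d_k\in Q_+$ of the points of a divisor. Such a stratum has dimension $k$. We use the following result, proved in [KS1, §3.3 and Ch. 4] and extended to coloured divisors in [KS2].

**Theorem** (Kapranov-Schechtman). *To a connected $Q_+$-graded braided Hopf algebra $A$ with finite-dimensional components there is functorially attached a factorizable family of perverse sheaves $\mathcal P_d(A)$ on $\mathbb A^d(\mathbb C)$. They are constructible for this stratification, and they have the following properties.*

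1. *At a divisor with multiplicities $d_1,\dots,d_k$, the stalk has cohomology $\bigotimes_a(\operatorname{Tor}^A)_{d_a}$, with $\operatorname{Tor}_j$ in degree $-j$.*
2. *The Verdier dual of $\mathcal P_d(A)$ is $\mathcal P_d(A^*)$.*
3. *The compactly supported cohomology of $\mathcal P_d(A)$ on the divisors supported in $\mathbb R$ is $A_d$, in degree zero.*
4. *The shuffle algebra and the Nichols algebra give the $*$-extension and the middle extension of the sign-twisted local system defined by the braiding.*

Property (3) is the dual form of their description of the inverse functor. For our braiding the local system in (4) is $\mathcal L$, so $\mathcal P_d(\mathfrak B)=K_d$. We record three consequences.

(a) The sheaf $\mathcal P_d(A)$ is an explicit complex whose stalks are sums of tensor products of components of $A$, with maps built from the Hopf structure. So a Hopf filtration of $A$ filters it, with associated graded $\mathcal P_d(\operatorname{gr}A)$.

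(b) A simple quotient of $\mathcal P_d(A)$ can have as its support the closure of the stratum $(d_1,\dots,d_k)$ only if $A$ has algebra generators in all the degrees $d_a$. This is (1) in degree $-k$. Dually, a simple subobject requires primitive elements in all these degrees.

(c) By (1), (2) and contraction to the origin, $H^j_c(\mathbb A^d,\mathcal P_d(A))$ is dual to $(\operatorname{Tor}_j^{A^*})_d$.

**3.2.2.**

**Proposition.** *We have $\mathcal P_d(\mathcal U)=\widehat K_d$. This sheaf has an increasing filtration $F_k$ with*
$$\operatorname{gr}^k\widehat K_d=\bigoplus_eK_{d-e}\star\mathcal S^k_e.\tag{3.1}$$

*Proof.* The algebras $\mathcal U$ and $\mathfrak A$ agree in degrees involving one colour. By (1) and (4), $\mathcal P_d(\mathcal U)$ therefore restricts to $j_*\mathcal L[|d|]$ on $\mathbb A^d_\bullet$. The generators and primitive elements of $\mathcal U$ each involve one colour. By (b), there is no subobject or quotient supported off $\mathbb A^d_\bullet$. This proves the first claim.

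By (a) and Proposition 2.2.3, it remains to compute the sheaf of $\mathfrak B\otimes\operatorname{Sym}\mathfrak z$. This Hopf algebra is further graded by the multiset $\{\beta_1,\dots,\beta_k\}$ of degrees used from $\mathfrak z$.

By (1), the corresponding summand is supported on the closure of one stratum: that with multiplicities $2\beta_1,\dots,2\beta_k$ and all other points simple. By (b), it is the middle extension from this stratum. So is the corresponding summand of (3.1), since multiplication is finite. On the stratum the two local systems agree by factorization. ∎

**3.2.3. Punctures.**

**Proposition.** *Let $X\subset\mathbb C$ be the complement of $k$ points. For each $d$, let $\mathcal N$ be a rank one local system on the space $X^{(d)}$ of divisors supported in $X$. Then, for $r\in[0,1)^I$ and $t\geq0$,*
$$\sum_{j,d}\dim H_c^j(X^{(d)},\widehat K_d\otimes\mathcal N)\,t^jr^d\le H(r)^ke^{tH(r)}.$$

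*Proof.* Draw disjoint parallel rays from the punctures to infinity. Then $X$ is the union of $k$ open arcs and an open disc. Stratify $X^{(d)}$ by the degree of the divisor on each piece.

Each stratum is a product of symmetric powers of the pieces, and is contractible. On it $\mathcal N$ is trivial and $\widehat K_d$ is an external product. An isotopy of a piece inside $\mathbb C$ preserves the stratification by multiplicities. So we may replace each arc by $\mathbb R$ and the disc by $\mathbb C$.

By (3), an arc contributes $\mathcal U$ in cohomological degree zero. By (c), the disc contributes the dual of $\operatorname{Tor}^{\mathcal U^*}$. Apply the excision sequences, Lemma 2.2.2 and Proposition 2.3.1. ∎

### 3.3. Passage to the finite field

**3.3.1.** Let $h\in\mathbb F_q[T]$ be squarefree, and let $X$ be the affine line with the roots of $h$ removed. Choose divisors $h_i\mid h$ for $i\in I$. Let $\mathcal N$ be the Kummer sheaf of $\prod_i\operatorname{Res}(h_i,f_i)$ on $X^{(d)}$.

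**Lemma.** *Over $\overline{\mathbb F}_q$, the groups $H_c^j(X^{(d)},K_d\otimes\mathcal N)$ and $H_c^j(X^{(d)},\widehat K_d\otimes\mathcal N)$ have the same dimensions as over $\mathbb C$ with $\deg h$ punctures. Moreover, $\widehat K_d$ has a filtration satisfying (3.1).*

*Proof.* Lift the roots of $h$ to the Witt ring of $\overline{\mathbb F}_q$, and identify an algebraic closure of its fraction field with $\mathbb C$. The nearby cycles functor $\Psi$ is exact on perverse sheaves and commutes with proper direct images and external products [Il, §4].

Let $\iota$ be the affine open embedding of $X^{(d)}$ in $\prod_i\operatorname{Sym}^{d_i}\mathbb P^1$. Consider the perverse sheaves $\iota_!(\mathcal F\otimes\mathcal N)[|d|]$, where $\mathcal F$ is one of
$$j'_!j_!\mathcal L,\qquad j'_!j_*\mathcal L,\qquad j'_*j_*\mathcal L.$$

The space of $|d|$ distinct ordered points of $X$ has a Fulton-MacPherson compactification. It is smooth and proper over the Witt ring, has relative normal crossings boundary, and maps to $\prod_i\operatorname{Sym}^{d_i}\mathbb P^1$. On it, extend the pullback of $\mathcal L\otimes\mathcal N$ by $*$ across some boundary components and by $!$ across the others. For a suitable choice, each of our three sheaves is the part of the direct image invariant under permutations of points of the same colour.

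The local system is tame, since $q$ is odd. Such extensions therefore commute with $\Psi$ [SGA7, XIII, 2.1.11], and so do our three sheaves.

The sheaves $\iota_!(K_d\otimes\mathcal N)$ and $\iota_!(\widehat K_d\otimes\mathcal N)$ are images of the natural maps between these three. By exactness they too commute with $\Psi$. Properness gives the first assertion. Applying $\Psi$ to the filtration of Proposition 3.2.2 gives the second. ∎

**3.3.2. The action of Frobenius.**

**Proposition.** *The filtration of $\widehat K_d$ is stable under Frobenius. There is an action of Frobenius on each $\mathfrak z_\beta$, with all eigenvalues equal to $q^{|\beta|}$, for which (3.1) is equivariant.*

*Proof.* The generic divisor in the support of a simple constituent of $\operatorname{gr}^k$ has exactly $k$ multiple points. Thus $F_k$ is the largest subobject all of whose constituents have at most $k$ such points. It follows that $F_k$ is stable under Frobenius and compatible with factorization.

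The summand of $\operatorname{gr}^1\widehat K_{2\beta}$ supported on the line $\{(T-b)^{2\beta}\}$ is geometrically constant. This defines the action on $\mathfrak z_\beta$.

On the generic stratum of each summand, factorization shows that (3.1) is equivariant. The extra Kummer sheaves of §3.1.2 are trivial there, because the multiple points have multiplicities in $2Q$. Both sides are middle extensions, so (3.1) is equivariant everywhere.

If $\beta$ is simple, then $\widehat K_{2\beta}=j_*\overline{\mathbb Q}_\ell[2]$ on the plane of quadratic polynomials. Its quotient along the discriminant is $\overline{\mathbb Q}_\ell(-1)[1]$, so the eigenvalue is $q$.

Otherwise $\beta$ involves two colours, and we take stalks at $T^{2\beta}$. The middle extension property gives $\mathcal H^{-1}(\widehat K_{2\beta})=0$ and $\mathcal H^0(F_0)=0$. Hence we have surjections
$$\mathcal H^{-2}(\widehat K_{2\beta}/F_1)\twoheadrightarrow\mathcal H^{-1}(F_1)\twoheadrightarrow\mathcal H^{-1}(\operatorname{gr}^1)=\mathfrak z_\beta.$$
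The stalk of $\operatorname{gr}^k$ lies in degrees $\le-k$. So the group on the left is a quotient of $\mathcal H^{-2}(\operatorname{gr}^2)$, which is the part of $\wedge^2\mathfrak z$ of root degree $\beta$. The eigenvalues are $q^{|\beta|}$ by induction. ∎

## 4. Twisted multiple Dirichlet series

We first estimate the coefficients at a prime, and then prove Theorem B.

### 4.1. The coefficients

**4.1.1.** Following [Sa], define $a(\mathbf f)$ to be $(-1)^{|d|}$ times the trace of Frobenius on the stalk of $K_d$ at $\mathbf f$. By §3.1.2, the function $a$ is twisted multiplicative. So is the function
$$b(\mathbf f)=\begin{cases}\prod_{i=1}^4\chi_{f_0}(f_i)&\text{if }f_0\text{ is squarefree},\\0&\text{otherwise}.\end{cases}$$

**Lemma.** *If $d_0\le1$, then $a(P^d)=b(P^d)$. If $|d|\ge2$, then $|a(P^d)|\le\tau(d)\,|P|^{|d|/2-1}$.*

*Proof.* If $d_0=0$, the sheaf is constant and both values are $1$. Let $d_0=1$. Étale locally near $P^d$, the function defining $\mathcal L$ is the product of the values of the nonconstant $f_i$ at the roots of $f_0$. These values form part of a coordinate system, and $\mathcal L$ has monodromy $-1$ around each of their zero loci. So the stalk vanishes unless $d_1=\dots=d_4=0$, as does $b(P^d)$. In the remaining case both values are $1$.

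For the bound, contraction identifies the stalk of $K_d$ at $T^d$ with $R\Gamma(\mathbb A^d,K_d)$. Since $\mathcal L$ is self-dual, Lemma 3.3.1 and §3.2.1(c) show that the stalk has total dimension $\tau(d)$. It lies in degrees $\le-2$, because $K_d$ is a middle extension and the small diagonal is a line. By purity its weights are at most $|d|-2$.

By factorization, the stalk at $P^d$ is a tensor product of $\deg P$ translates of this stalk, with Frobenius permuting the factors cyclically. Up to signs, the trace is therefore that of the $(\deg P)$-th power of Frobenius on one factor. ∎

**4.1.2.**

**Corollary.** *Fix $\kappa>0$. For $|u_0|\le q^{-1/4}$ and $|u_1|,\dots,|u_4|\le q^{-\kappa}$,*
$$\sum_{d:\ d_0\ge2}|a(P^d)x^{P^d}|\le C\,|P|^{-1}|u_0|^{2\deg P},$$
*where $C$ depends only on $q$ and $\kappa$.*

*Proof.* Put $r=(q^{-1/4},q^{-\kappa},\dots,q^{-\kappa})$. For $d_0\geq2$ we have $|u^d|^{\deg P}\le q^{1/2}|u_0|^{2\deg P}r^d$. Apply Lemma 4.1.1 and Proposition 2.3.1. ∎

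### 4.2. Analytic continuation

**4.2.1.** Let $h$ be squarefree. A *quadratic twist modulo $h$* is a function
$$\psi(\mathbf f)=\prod_{i\in I}\varepsilon_i^{\deg f_i}\chi_{h_i}(f_i),\qquad h_i\mid h,\quad\varepsilon_i=\pm1.$$
We define
$$Z(u;h,\psi)=\sum_{\gcd(f_0\cdots f_4,\,h)=1}a(\mathbf f)\psi(\mathbf f)x^{\mathbf f}.$$

**4.2.2. Proof of Theorem B.** Since $\Delta$ is even in each variable, we may assume that all $\varepsilon_i=1$. Take $X$ and $\mathcal N$ as in §3.3.1. By the trace formula,
$$Z(u;h,\psi)=\sum_d(-1)^{|d|}\operatorname{tr}\big(\mathrm{Fr}\mid R\Gamma_c(X^{(d)},K_d\otimes\mathcal N)\big)\,x^d.$$
Let $\widehat Z$ be the same series with $\widehat K_d$ in place of $K_d$.

The sheaf $\mathcal N$ is trivial on squares. By Proposition 3.3.2 and the Künneth formula, the compactly supported cohomology of $\bigoplus_d\operatorname{gr}\widehat K_d\otimes\mathcal N$ is
$$\Big(\bigoplus_dH_c^*(X^{(d)},K_d\otimes\mathcal N)\Big)\otimes\operatorname{Sym}\Big(\bigoplus_\beta\mathfrak z_\beta\otimes H_c^*(X)[1]\Big).\tag{4.1}$$
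Put $z_\beta=\dim\mathfrak z_\beta\le\operatorname{mult}\beta$, and note that $q^{|\beta|}x^{2\beta}=u^{2\beta}$. Taking traces in (4.1) gives
$$Z(u;h,\psi)\prod_\beta(1-qu^{2\beta})^{z_\beta}=\widehat Z(u)\prod_\beta\prod_{P\mid h}\big(1-u^{2\beta\deg P}\big)^{z_\beta}.\tag{4.2}$$

We next bound the eigenvalues in (4.1). The group $H^j_c(X^{(d)},K_d\otimes\mathcal N)$ vanishes for $j<0$, since $X^{(d)}$ is affine. By Deligne's theorem, its eigenvalues have absolute value at most $q^{(|d|+j)/2}$. For $j=0,1$, the eigenvalues on $\mathfrak z_\beta\otimes H_c^{j+1}(X)$ have absolute value $q^{|2\beta|/2+j}$.

Hence every eigenvalue on $H_c^j(X^{(d)},\widehat K_d\otimes\mathcal N)$ has absolute value at most $q^{|d|/2+j}$. By Lemma 3.3.1 and Proposition 3.2.3 with $t=q$, the series $\widehat Z$ converges absolutely for $|u_i|\le r_i$, and
$$|\widehat Z(u)|\le H(r)^{\deg h}e^{qH(r)}.$$

The double product in (4.2) is bounded by $H(r)^{\deg h}$. The factors of $\Delta$ that are missing from the left side of (4.2) are together bounded by $e^{qH(r)}$. This proves the theorem. ∎

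## 5. The fourth moment

In this section implied constants depend only on $q$, on $\epsilon$, and on the absolute constant $\kappa$ chosen next.

### 5.1. The squarefree sieve

**5.1.1. Parameters.** For $0<\kappa<1/4$, put $r=(q^{-1/4},q^{-\kappa},\dots,q^{-\kappa})$. By (2.1) and $q\ge3$, we have $H(r)^2\le q^A$ for some $A\ge1$ that is independent of $q$ and satisfies $A=O(\log(1/\kappa))$. Set
$$\theta=\frac1{4A+3}.$$
Fix $\kappa$ so small that $20\kappa\le\theta$. Let $\mathbb T$ be the torus $|u_1|=\dots=|u_4|=q^{-\kappa}$.

**5.1.2.**

**Proposition.** *For $\mathbf u\in\mathbb T$ and $|u_0|\le q^{-1/2+\theta}$,*
$$\Delta(u)Z(u;h,\psi)\ll|h|^{4A\theta+\epsilon}.$$

*Proof.* On the circle $|u_0|=q^{-1/4}$, Theorem B gives the bound $O(|h|^A)$. We show that on the circle $|u_0|=q^{-1/2-2\epsilon}$ the bound is $O(|h|^\epsilon)$. Hadamard's three circles theorem, with $\epsilon$ arbitrarily small, then gives the result.

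Fix $f_0$, and split each of $f_1,\dots,f_4$ into a part dividing a power of $f_0$ and a part prime to $f_0$. By twisted multiplicativity, the sum over the parts prime to $f_0$ is
$$\prod_{i=1}^4\ \sum_{\gcd(f,\,f_0h)=1}\chi_{f_0h_i}(f)(\varepsilon_ix_i)^{\deg f}.$$
Each factor is a quadratic $L$-function or a zeta function, with some Euler factors removed. On $\mathbb T$ the product is $O(|f_0h|^\epsilon)$. This is the Lindelöf bound, a standard consequence of Weil's theorem; the pole of the zeta function lies off $\mathbb T$.

Sum absolutely over $f_0$ and the remaining parts, absorbing $|f_0|^\epsilon$ into $u_0$. By Lemma 4.1.1 and Corollary 4.1.2, the total is
$$\ll|h|^\epsilon\prod_P\big(1+|P|^{-1-\epsilon}+C|P|^{-2-2\epsilon}\big)\ll|h|^\epsilon.$$
This rearrangement is valid for small $\mathbf u$. It extends to $\mathbb T$ by analytic continuation of each coefficient in $u_0$. Finally, $\Delta$ is bounded on the region considered. ∎

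**5.1.3.** Put $y=q^{1/2}u_0$ and $u_S=\prod_{i\in S}u_i$. Consider
$$\mathcal M=\sum_{\mathbf f}b(\mathbf f)\chi_{f_0}(m)x^{\mathbf f}=\sum_{n\ge0}q^{-n}M_n(\mathbf u)y^n,\qquad\Delta_1=\prod_S(1-y^2u_S^2).$$
Here $M_0=\prod_{i=1}^4(1-q^{1/2}u_i)^{-1}$, and $\Delta_1$ is the part of $\Delta$ coming from roots of level one.

**Proposition.** *For $\mathbf u\in\mathbb T$, the series $\Delta_1\mathcal M$ is holomorphic in $|y|<q^\theta$ and is $O(|m|)$ there.*

*Proof.* Let $c$ be the twisted multiplicative function whose values for $d\ne0$ are
$$c(P^d)=b(P^d)-a(P^d)\quad(P\nmid m),\qquad c(P^d)=b(P^d)\quad(P\mid m).$$
Expanding $b$ one prime at a time gives
$$\mathcal M=\sum_{\mathbf g}c(\mathbf g)\chi_{g_0}(m)\,x^{\mathbf g}\,Z(u;h_{\mathbf g},\psi_{\mathbf g}).\tag{5.1}$$
Here $h_{\mathbf g}$ is the product of the primes dividing $mg_0\cdots g_4$, and $\psi_{\mathbf g}(\mathbf f)=\chi_{f_0}(m)[\mathbf f,\mathbf g]$. By reciprocity, $\psi_{\mathbf g}$ agrees with a quadratic twist modulo $h_{\mathbf g}$ on tuples prime to $h_{\mathbf g}$.

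Multiply (5.1) by $\Delta$, and work on the polydisc $|y|\le q^\theta$, $|u_i|\le q^{-\kappa}$. By the maximum principle, Proposition 5.1.2 holds throughout it.

If $P\nmid m$, Lemma 4.1.1 shows that $c(P^d)=0$ for $d_0\le1$, and that $c(P^d)=-a(P^d)$ otherwise. If $P\mid m$, only terms with $d_0=0$ contribute, and their absolute sum is at most $(1-3^{-1/2})^{-4}$. By Corollary 4.1.2, the series therefore converges absolutely and uniformly, with sum
$$\ll|m|^{4A\theta+\epsilon}\prod_P\big(1+C|P|^{-2+2\theta+4A\theta+\epsilon}\big)\ll|m|.$$
The last step uses $(4A+2)\theta<1$.

It remains to divide by the factors of $\Delta$ of level different from one. On $\mathbb T$, those of level zero have $|qu_i^2|=q^{1-2\kappa}>1$. Those of level $k\ge2$ have $|qu^{2\beta}|\le q^{1-k(1-2\theta)}<1$. So their product is holomorphic and bounded away from zero. ∎

### 5.2. The main term

**5.2.1. Reaching the critical line.** Fix a parity. Let $\mathcal M'$ be the part of $\mathcal M$ with $n\ge1$ of that parity, and write
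$$N(y,\mathbf u)=\Delta_1\mathcal M'=\sum_nN_n(\mathbf u)y^n.$$
Each $N_n$ is a polynomial of degree at most $n$ in each $u_i$. By Proposition 5.1.3, it is $O(|m|q^{-\theta n})$ on $\mathbb T$.

A polynomial of degree at most $n$ grows by a factor at most $\lambda^n$ when the radius is multiplied by $\lambda\geq1$. Applying this in four variables gives
$$N_n(\mathbf u)\ll|m|\,q^{-(\theta-8\kappa)n}\qquad(|u_i|\le q^\kappa).$$
Put $\eta=\theta/2$, so that $4\kappa<\eta<\theta-8\kappa$. Then $N$ is holomorphic and $O(|m|)$ for $|y|\le q^\eta$ and $|u_i|<q^\kappa$.

**5.2.2. Proof of Theorem A.** Let $\mathcal A$ be the region $q^{-\kappa}<|u_i|<q^\kappa$. For $\mathbf u\in\mathcal A$, the zeros $y=\pm u_S^{-1}$ of $\Delta_1$ lie inside the circle $|y|=q^\eta$, at a distance from it that is bounded below.

Extract the coefficient of $y^n$ in $N/\Delta_1$, and move the contour to this circle. If the $u_S^2$ are distinct and $n$ has the chosen parity, we obtain
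$$q^{-n}M_n(\mathbf u)=\sum_Sc_S(\mathbf u)\,u_S^n+O(|m|q^{-\eta n}),\tag{5.2}$$
where
$$c_S(\mathbf u)=\frac{N(u_S^{-1},\mathbf u)}{\prod_{S'\ne S}\big(1-u_{S'}^2u_S^{-2}\big)}.$$
The error term is the integral over the circle. It is holomorphic on all of $\mathcal A$, and its bound is uniform there. Hence the sum over $S$ extends holomorphically to $\mathcal A$, and (5.2) holds everywhere on $\mathcal A$. It remains to identify the $c_S$.

The function $c_\emptyset$ is meromorphic on the whole polydisc $|u_i|<q^\kappa$. When all $|u_i|<1$, the only possible poles of $N/\Delta_1$ in $|y|\le1$ are $y=\pm1$. Thus $q^{-n}M_n(\mathbf u)\to c_\emptyset(\mathbf u)$ as $n\to\infty$ in the parity class.

For fixed $f$, orthogonality gives
$$\lim_{n\to\infty}q^{-n}\sum_{D\in\mathcal H_n}\chi_D(f)=\begin{cases}(1-q^{-1})\prod_{P\mid f}\dfrac{|P|}{|P|+1}&\text{if }f\text{ is a square},\\0&\text{otherwise}.\end{cases}$$
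For small $\mathbf u$, dominated convergence therefore gives $c_\emptyset=(1-q^{-1})E_m$. By analytic continuation this holds on the polydisc.

Finally, the functional equation gives
$$M_n(\mathbf u)=M_n(\mathbf u^S)\prod_{i\in S}X_n(u_i),$$
and $u^{-n}X_n(u)$ depends only on the parity of $n$. Apply (5.2) to both sides. When the $u_{S'}^2$ are distinct, the coefficients in an expansion of the form (5.2) are unique, because $|u_{S'}|>q^{-\eta}$. Comparing the coefficients of $u_S^n$ yields
$$c_S(\mathbf u)\,u_S^n=(1-q^{-1})E_m(\mathbf u^S)\prod_{i\in S}X_n(u_i).$$
Substituting this into (5.2) proves the theorem. ∎
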